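\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbD}{\mathbb{D}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcJ}{\mathcal{J}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\lev}{lev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[On Cohen--Macaulay reduction of families]{On Cohen--Macaulay reduction of families in arbitrary characteristic}
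\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, after an alteration of the base alone, every family of smooth projective varieties extends to a flat projective family with geometrically reduced Cohen--Macaulay fibres. No restriction is placed on the dimension of the base, the dimension of the fibres, or the characteristic. In particular, smooth projective varieties with a fixed Hilbert polynomial have reduced Cohen--Macaulay limits in a single bounded family over $\mbZ$.
\end{abstract}

\maketitle

\section{Introduction}

Many arguments in birational geometry and moduli theory begin by extending a family of smooth varieties over the boundary of its base, in such a way that the new fibres are mildly singular. In characteristic zero this is achieved by \emph{semistable reduction} when the base is a curve (see \cite{KKMS}), and by the weak semistable reduction of Abramovich and Karu in general (see \cite{AK00}). These theorems alter only the base, and the fibres they produce are reduced and Cohen--Macaulay. The total space therefore stays normal and Cohen--Macaulay after any further alteration of the base by a smooth variety.

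Far less is available in positive and mixed characteristic. The results of de Jong (see \cite{dJ96,dJ97}) alter the generic fibre as well as the base. When the total space has dimension three, one can start from the resolution of Cossart and Piltant \cite{CP19}, and Hacon and Witaszek \cite{HW22} showed that, over a curve defined over a perfect field of any characteristic $p>0$, the resulting dlt degeneration can be simplified by the Minimal Model Program. In higher dimensions this starting point is missing. Furthermore, the Minimal Model Program does not control depth in characteristic $p>0$: terminal singularities need not be Cohen--Macaulay \cite{Tot19}, and limits of stable threefolds can fail Serre's condition $S_2$ \cite{Kol23}.

In this article we show that the two properties of the fibres singled out above can nevertheless always be arranged. Our main theorem reads as follows.

\begin{theorem} \label{thm:main}
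Let $S$ be an integral scheme which is quasi-projective over an excellent ring of finite Krull dimension, and let $f \colon X \to S$ be a projective morphism. Let $U \subseteq S$ be a dense open subset over which $f$ is flat, with integral, normal, and Cohen--Macaulay geometric fibres. Then there exist a projective alteration $S' \to S$ and a projective morphism $g \colon X' \to X \times_S S'$ such that
\begin{enumerate}
\item $g$ is an isomorphism over the preimage of $U$ in $S'$, and
\item $X' \to S'$ is flat, and all of its fibres are geometrically reduced and Cohen--Macaulay.
\end{enumerate}
\end{theorem}

This falls well short of semistable or dlt reduction. We control the depth and the multiplicities of the fibres, but not discrepancies, and we prove nothing about the existence of flips or resolutions.

Two earlier results come closest to Theorem \ref{thm:main}. The reduced fibre theorem of Bosch, L\"utkebohmert, and Raynaud (see \cite{BLR95,dJ97}, cf.\ \cite{AK10}) gives the statement with the words ``and Cohen--Macaulay'' removed from (2). The Macaulayfication theorems of Faltings, Kawasaki, and \v{C}esnavi\v{c}ius (see \cite{Fal78,Kaw00,Ces21}) make a given scheme Cohen--Macaulay. The two constructions undo each other. Macaulayfication blows up very non-reduced centres and so creates non-normal divisors, while the reduced fibre theorem normalises and so creates new points of low depth. Even for a single variety, it has been a question whether one can find a birational model which is normal and Cohen--Macaulay at once (cf.\ \cite{Kov17}).

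We get around this by blowing up only complete intersections of codimension two. They contain a thick neighbourhood of the non-Cohen--Macaulay locus and are otherwise general, so no divisor is extracted over this locus. The use of annihilators of local cohomology goes back to the works on Macaulayfication just cited, and general centres were used by Brodmann \cite{Bro83} to preserve normality when the non-Cohen--Macaulay locus is small.

Such a blow-up typically makes the non-Cohen--Macaulay locus larger, and we turn this to our advantage. We attach to the dualising complex an integer, its \emph{level}, which bounds the dimension of this locus from below, and we prove that each normalised blow-up raises the level. Since a normal scheme is Cohen--Macaulay in codimension two, the locus must eventually be empty. If the fibres have dimension $d \geq 1$, then $d-1$ blow-ups are enough. As the centres can be chosen uniformly, the argument applies to all one-parameter degenerations in $S$ at the same time.

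The same method answers the question about a single variety.

\begin{theorem}[Normal Macaulayfication] \label{thm:absolute}
Let $X$ be a projective variety over an algebraically closed field, and let $U \subseteq X$ be a dense open subset which is normal and Cohen--Macaulay. Then there exists a projective birational morphism $X' \to X$, an isomorphism over $U$, such that $X'$ is a normal Cohen--Macaulay variety.
\end{theorem}

Theorem \ref{thm:main} has the following consequences.

\begin{corollary}[{Birational form, cf.\ \cite{AK00}}] \label{cor:birational}
Let $X \to S$ be a morphism of projective varieties over a field, with geometrically integral generic fibre. Then there exist an alteration $S' \to S$ with $S'$ regular and a projective birational morphism from a variety $X'$ onto the main component of $X \times_S S'$, such that $X' \to S'$ is flat with geometrically reduced Cohen--Macaulay fibres. Moreover, $X' \times_{S'} S''$ is normal and Cohen--Macaulay for every dominant morphism $S'' \to S'$ from a regular variety.
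\end{corollary}

\begin{corollary}[Bounded limits] \label{cor:bounded}
Fix an integer $M$ and a polynomial $h$. There exist a projective $\mbZ$-scheme $T$ and a flat projective morphism $Y \to T$ with geometrically reduced Cohen--Macaulay fibres such that the following holds. For every valuation ring $R$ with algebraically closed fraction field $K$, and every smooth variety $X \subseteq \mbP^M_K$ with Hilbert polynomial $h$, there is a morphism $\Spec R \to T$ for which $Y \times_T \Spec K \simeq X$.
\end{corollary}

\begin{corollary}[Models over valuation rings] \label{cor:valuation}
Let $R$ be a valuation ring, of any rank, with algebraically closed fraction field. Let $X$ be a projective $R$-scheme of finite presentation whose generic fibre is a normal Cohen--Macaulay variety. Then there exists a projective morphism $X' \to X$, an isomorphism on generic fibres, such that $X'$ is flat and of finite presentation over $R$ with geometrically reduced Cohen--Macaulay fibres.
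\end{corollary}

The layout of the article is as follows. Section 2 fixes conventions and recalls the reduced fibre theorem and some facts on duality. Section 3 contains the proofs of Theorem \ref{thm:main} and Theorem \ref{thm:absolute}. The three corollaries are deduced in Section 4.

\section{Preliminaries}

By a \emph{variety} we mean an integral separated scheme of finite type over a field. A \emph{base scheme} is an integral scheme which is quasi-projective over an excellent ring of finite Krull dimension. An \emph{alteration} is a projective, surjective, generically finite morphism of integral schemes. An alteration of a base scheme is again a base scheme. A base scheme $S$ carries an ample line bundle, so every projective $S$-scheme embeds in some $\mbP^M_S$. For an $S$-scheme $X$ and a morphism $\Spec R \to S$, we write $X_R$ for the base change.

We use two standard facts about a flat projective morphism $X \to S$ onto a base scheme. If the generic fibre is integral of dimension $d$, then $X$ is integral and all the fibres have pure dimension $d$. If $S$ and all the fibres are normal, then $X$ is normal. We also use the following consequence of Serre's criterion: a flat scheme of finite type over a discrete valuation ring, with normal generic fibre and reduced special fibre, is normal.

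\subsection{The reduced fibre theorem}
We need the version in which the base change is an alteration. It also follows from the properness of the stack of branchvarieties \cite{AK10}.

\begin{theorem}[{\cite{BLR95}, \cite[Section 2]{dJ97}}] \label{thm:rft}
Let $S$ be a base scheme and let $X \to S$ be a projective morphism whose geometric generic fibre is integral and normal. Then there exist an alteration $S' \to S$ and a finite morphism $\nu \colon X' \to X \times_S S'$, which is an isomorphism on the generic fibres over $S'$, such that $X' \to S'$ is flat with geometrically reduced fibres.
\end{theorem}

\begin{remark} \label{rem:rft}
The conclusion persists under further alterations of $S'$, so we always take $S'$ to be normal. Suppose that $X \to S$ is flat with geometrically normal fibres over a dense open subset $U$, and let $U' \subseteq S'$ be its preimage. Then $\nu$ is an isomorphism over $U'$. Indeed, there it is a finite birational morphism of integral schemes with normal target.
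\end{remark}

\subsection{Duality} \label{ss:duality}
In this subsection $R$ is a field or a discrete valuation ring. An \emph{$R$-variety} is an integral scheme which is projective and flat over $R$. We refer to \cite{Har66} for the facts below.

If an $R$-variety $V$ is embedded in $\mbP = \mbP^M_R$ with codimension $c$, then
\[
\mcK_V = R\mcH om_{\mbP}(\mcO_V, \omega_{\mbP/R})[c]
\]
is a dualising complex of $V$, independent of the embedding. It lives in non-negative degrees, and $\omega_V = \mcH^0(\mcK_V)$ is torsion-free of rank one. The functor $\mbD_V = R\mcH om_V(-, \mcK_V)$ preserves $D^b_{\mathrm{coh}}(V)$ and satisfies $\mbD_V \mbD_V \simeq \mathrm{id}$. It has the following properties.
\begin{enumerate}
\item[(D1)] For a coherent sheaf $\mcF$, we have $\mcH^i(\mbD_V \mcF) = 0$ when $i < \codim \Supp \mcF$.
\item[(D2)] For a finite morphism of $R$-varieties $\nu \colon V \to W$, we have $\nu_* \mbD_V \simeq \mbD_W \nu_* [\dim W - \dim V]$.
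\item[(D3)] For a $\mbP^1$-bundle $q \colon P \to V$, we have $\mbD_P\, q^*(-) \simeq q^* \mbD_V(-) \otimes \omega_{P/V}$.
\end{enumerate}

\begin{definition}
The \emph{deficiency complex} of a coherent sheaf $\mcF$ on $V$ is
\[
C(\mcF) = \tau_{\geq 1} \mbD_V \mcF.
\]
We write $C(V) = C(\mcO_V) = \tau_{\geq 1}\mcK_V$ and $\mcF^{\vee} = \mcH^0(\mbD_V \mcF) = \mcH om(\mcF, \omega_V)$.
\end{definition}

The support of $C(V)$ is the non-Cohen--Macaulay locus of $V$. In particular, it has codimension at least three when $V$ is normal.

Lastly, we record a well-known way of passing from cohomology modules to complexes.

\begin{lemma} \label{lem:ghost}
Let $C$ be a complex of modules over a ring $A$ with at most $\ell$ non-zero cohomology modules, each killed by an ideal $\mathfrak a$. Then every element of $\mathfrak a^{\ell}$ acts as zero on $C$ in the derived category $D(A)$.
\end{lemma}
\begin{proof}
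Let $H^m(C)$ be the top non-zero cohomology module. For $a \in \mathfrak a$, the composite $C \xrightarrow{a} C \to H^m(C)[-m]$ vanishes, so multiplication by $a$ factors through $\tau_{<m} C$. By induction, $\mathfrak a^{\ell - 1}$ acts as zero on $\tau_{<m}C$.
\end{proof}

We say that a section $x$ of a line bundle on $V$ \emph{locally kills} $C \in D^b_{\mathrm{coh}}(V)$ if $V$ is covered by open subsets on which the line bundle is trivial and multiplication by $x$ on $C$ is zero in the derived category.

\section{The proof of Theorem \ref{thm:main}}

We first analyse a single blow-up over a field or a discrete valuation ring. We then show that its centre can be chosen uniformly over an arbitrary base.

\subsection{The level}
We keep the notation of Subsection \ref{ss:duality}.

\begin{definition}
Let $V$ be an $R$-variety and let $C \in D^b_{\mathrm{coh}}(V)$. A \emph{descendant} of $C$ is a complex isomorphic to one obtained from $C$ by a finite, possibly empty, sequence of shifts, truncations $\tau_{\geq m}$, and applications of $\mbD_V$. The \emph{level} of $C$ is
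\[
\lev C = \inf \dim \overline{\{\xi\}},
\]
where $\xi$ runs over the associated points of all cohomology sheaves of all descendants of $C$. In particular, $\lev 0 = \infty$. We set $\lev V = \lev C(V)$.
\end{definition}

\begin{lemma} \label{lem:level}
Let $V$ be an $R$-variety and let $C, C' \in D^b_{\mathrm{coh}}(V)$.
\begin{enumerate}
\item If $C'$ is a descendant of $C$, then $\lev C' \geq \lev C$.
\item If $C$ and $C'$ are isomorphic on each member of an open cover of $V$, then $\lev C = \lev C'$.
\item We have $\lev (C \oplus C') = \min(\lev C, \lev C')$.
\item If $\nu \colon V \to W$ is a finite morphism of $R$-varieties, then $\lev \nu_* C = \lev C$.
\item If $q \colon P \to V$ is a $\mbP^1$-bundle, then $\lev q^*C = \lev C + 1$.
\item If $V$ is normal and $\lev V \geq \dim V - 2$, then $V$ is Cohen--Macaulay.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) is clear. Assertions (2) and (3) hold because the three operations commute with restriction to open subsets and with finite direct sums.

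The functor $\nu_*$ is exact. By (D2), the descendants of $\nu_*C$ are therefore exactly the pushforwards of the descendants of $C$. The associated points of $\nu_*\mcF$ are the images of those of $\mcF$, and $\nu$ preserves the dimension of closed subsets. This gives (4).

The functor $q^*$ is exact too. By (D3), the descendants of $q^*C$ are, up to twists by line bundles, exactly the pullbacks of the descendants of $C$. The associated points of $q^*\mcF$ are the generic points of the fibres over the associated points of $\mcF$. This gives (5).

In (6), if $C(V) \neq 0$, then $\lev V \leq \dim \Supp C(V) \leq \dim V - 3$.
\end{proof}

Descendants enter the definition because of the next lemma.

\begin{lemma} \label{lem:hull}
Let $B$ be an $R$-variety which is regular in codimension one, and let $\nu \colon V' \to B$ be a finite birational morphism from a normal $R$-variety. Then $\lev V' \geq \lev B$.
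\end{lemma}
\begin{proof}
Let $\mcF$ be a coherent sheaf on $B$. Applying $\mbD_B$ to the triangle $\mcF^{\vee} \to \mbD_B \mcF \to C(\mcF)$, we get a triangle
\[
\mcF \to \mbD_B(\mcF^{\vee}) \to \big(\mbD_B C(\mcF)\big)[1].
\]
As $\mcF$ lives in degree zero, the second map is an isomorphism on $\mcH^i$ for $i \geq 1$. Hence
\[
C(\mcF^{\vee}) \simeq \tau_{\geq 1}\Big(\big(\mbD_B C(\mcF)\big)[1]\Big)
\]
is a descendant of $C(\mcF)$. Taking $\mcF = \mcO_B$ and then $\mcF = \mcO_B^{\vee} = \omega_B$, we see that $C(\omega_B^{\vee})$ is a descendant of $C(B)$.

The sheaf $\nu_*\mcO_{V'}/\mcO_B$ is supported in codimension at least two. By (D1) and (D2), it follows that
\[
\nu_*\omega_{V'} \simeq (\nu_*\mcO_{V'})^{\vee} \simeq \omega_B.
\]
Using (D2) again, we obtain
\[
\omega_B^{\vee} \simeq \nu_*\mcH om(\omega_{V'}, \omega_{V'}) \simeq \nu_*\mcO_{V'},
\]
where the last isomorphism holds because $V'$ is normal and $\omega_{V'}$ is torsion-free of rank one. Thus $\nu_*C(V') \simeq C(\nu_*\mcO_{V'})$ is a descendant of $C(B)$, and we conclude by Lemma \ref{lem:level}(1) and (4).
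\end{proof}

Given sections $x$ and $y$ of line bundles $L$ and $L'$ on a scheme $V$, we write
\[
B(x,y) \subseteq P = \mathrm{Proj}_V\, \mathrm{Sym}(L^{-1} \oplus L'^{-1})
\]
for the subscheme defined locally by $uy - vx = 0$, where $u$ and $v$ are the homogeneous coordinates given by local trivialisations of $L$ and $L'$. Its formation commutes with base change, and $B(x,y) \to V$ is an isomorphism wherever $x$ is invertible. The following proposition is the key step.

\begin{proposition} \label{prop:step}
Let $V$ be a normal $R$-variety, and let $x$ and $y$ be non-zero sections of line bundles on $V$ with common zero locus $\Gamma$. Suppose that
\begin{enumerate}
\item every irreducible component of $\Gamma$ has codimension two,
\item at every generic point $\xi$ of $\Gamma$, the ring $\mcO_{V,\xi}$ is regular and $y \notin \mathfrak m_{\xi}^2$, and
\item $x$ and $y$ locally kill $C(V)$.
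\end{enumerate}
Then $B = B(x,y)$ is an $R$-variety, and for every finite birational morphism $V' \to B$ from a normal $R$-variety we have
\[
\lev V' \geq \lev V + 1.
\]
\end{proposition}
\begin{proof}
Since $V$ satisfies $S_2$, assumption (1) shows that $x,y$ is a regular sequence at each point of $\Gamma$. Hence $B$ is the blow-up of the ideal $(x,y)$, and so it is an $R$-variety.

We check that $B$ is regular in codimension one. Over $V \setminus \Gamma$ this follows from the normality of $V$. Any other point of codimension one is the generic point of the fibre $\mbP^1$ over a generic point $\xi$ of $\Gamma$. Its local ring is $A/(y - tx)$, where $t = v/u$ and $A$ is the localisation of $\mcO_{V,\xi}[t]$ at $\mathfrak m_{\xi}[t]$. The ring $A$ is regular, with cotangent space $(\mathfrak m_{\xi}/\mathfrak m_{\xi}^2) \otimes_{k(\xi)} k(\xi)(t)$. By (2), the class of $y - tx$ in this space is non-zero, and so $A/(y-tx)$ is regular. In view of Lemma \ref{lem:hull}, it now suffices to show that $\lev B \geq \lev V + 1$.

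Let $q \colon P \to V$ be the $\mbP^1$-bundle and let $i \colon B \to P$ be the inclusion. Consider the triangulated functor
\[
\Phi(G) = q^*G \otimes^{L}_{\mcO_P} i_*\big(\omega_{P/V}(B)|_B\big).
\]
Locally on $P$, the complex $\Phi(G)$ is the cone of multiplication by $uy - vx$ on $q^*G$. By (D2) and (D3), we have $i_*\mcK_B \simeq \Phi(\mcK_V)$. The triangle $\omega_V \to \mcK_V \to C(V)$ thus yields a triangle
\[
\Phi(\omega_V) \to i_*\mcK_B \to \Phi(C(V)).
\]
The sheaf $q^*\omega_V$ is torsion-free, so $\Phi(\omega_V)$ lives in degree zero. Consequently,
\[
i_*C(B) \simeq \tau_{\geq 1}\Phi(C(V)).
\]
By (3), multiplication by $uy - vx$ on $q^*C(V)$ is locally zero in the derived category. Therefore $\Phi(C(V))$ is locally isomorphic to $q^*C(V) \oplus q^*C(V)[1]$, and Lemma \ref{lem:level} gives
\[
\lev B = \lev i_*C(B) \geq \lev \Phi(C(V)) = \lev q^*C(V) = \lev V + 1. \qedhere
\]
\end{proof}

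\subsection{The choice of the centres}
Deficiency complexes do not commute with base change. We show first that a single ideal nevertheless kills all of them.

\begin{lemma} \label{lem:uniform}
Let $S$ be a base scheme and let $X \to S$ be a flat projective morphism with geometrically integral generic fibre. Let $Z \subseteq X$ be the closed set of points at which the fibres are not Cohen--Macaulay. Then there exists a coherent ideal $\mcJ \subseteq \mcO_X$ with zero set $Z$ and the following property. For every dominant morphism $\Spec R \to S$, where $R$ is a field or a discrete valuation ring, and every line bundle $L$ on $X_R$, each section of $\mcJ \cdot L$ locally kills $C(X_R)$.
\end{lemma}
\begin{proof}
Let $d$ be the dimension of the fibres, embed $X$ in $\mbP^M_S$, and set $c = M - d$. Cover $\mbP^M_S$ by finitely many affine open subsets lying over affine open subsets of $S$. Let $\Spec A$ be one of them, and let $I \subseteq \mathfrak a \subseteq A$ be the ideals of $X$ and of $Z_{\mathrm{red}}$.

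Choose a resolution of $A/I$ by finite free $A$-modules. Denote its syzygy modules by $N_j$, where $N_0 = A/I$. Since $A$ and $A/I$ are flat over $S$, so are all the $N_j$, and the resolution stays exact after any base change. Away from $Z$, the restriction of $N_c$ to each fibre of $\mbP^M_S \to S$ is locally free, by the Auslander--Buchsbaum formula. By flatness over $S$, the module $N_c$ is itself locally free away from $Z$.

It follows that $\Ext^1_A(N_c, N_{c+1})$ is killed by some power $\mathfrak a^m$. In particular, $\mathfrak a^m$ kills the class of the extension which defines $N_{c+1}$. This means that multiplication on $N_c$ by any element of $\mathfrak a^m$ factors through a free module. Such a factorisation survives base change, so $\mathfrak a^m$ kills
\[
\Ext^{c+i}_{A_R}\big((A/I)_R, A_R\big) \simeq \Ext^i_{A_R}\big((N_c)_R, A_R\big) \qquad \text{for all } i \geq 1.
\]
Up to a twist by a line bundle, these are the cohomology modules of $C(X_R)$ on this chart. At most $d+1$ of them are non-zero, as $A_R$ is regular of dimension at most $M+1$. Take one $m$ for all the charts. By Lemma \ref{lem:ghost}, the $m(d+1)$-th power of the ideal of $Z_{\mathrm{red}}$ has the required property.
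\end{proof}

Next, we need a Bertini theorem which holds on every fibre at once.

\begin{lemma} \label{lem:bertini}
Let $S$ be a base scheme and let $X \to S$ be a flat projective morphism with geometrically reduced fibres of pure dimension $d \geq 2$. Let $\mcJ \subseteq \mcO_X$ be a coherent ideal whose zero set $Z$ meets each fibre in dimension at most $d-2$. Then, after base change by an alteration of $S$, there exist a line bundle $L$ on $X$ and a section $y$ of $\mcJ \cdot L$ such that, for every geometric point $s$ of $S$,
\begin{enumerate}
\item the zero scheme $Y_s \subseteq X_s$ of $y$ has pure dimension $d-1$, and
\item both $X_s$ and $Y_s$ are smooth at the generic points of $Y_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $r = \dim S + 1$ and embed $X$ in $\mbP^M_S$. Since $X$ has an ample line bundle, some twist $\mcJ \cdot L_0$ is generated by finitely many global sections. Multiplying these by all monomials of degree $2r-1$, we obtain sections $y_0, \ldots, y_N$ of $\mcJ \cdot L_1$, where $L_1 = L_0(2r-1)$.

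Let $s = \Spec \kappa$ be a geometric point of $S$. Forms of degree $2r-1$ separate first-order jets at any $r$ distinct points of $\mbP^M_{\kappa}$. Hence, for distinct closed points $z_1, \ldots, z_r \in X_s \setminus Z$, the map
\begin{equation} \label{eq:jets}
\kappa^{N+1} \to \bigoplus_{j=1}^r L_1 \otimes \mcO_{X_s}/\mathfrak m_{z_j}^2, \qquad \lambda \mapsto y_{\lambda} = \sum_i \lambda_i y_i,
\end{equation}
is surjective.

Let $Y \subseteq X \times_S \mbP^N_S$ be the zero scheme of the universal section $y_{\lambda}$. Let $W \subseteq Y$ be the closed set of points at which the fibre of $\Omega_{Y/\mbP^N_S}$ has dimension at least $d$, or the fibre of $\Omega_{X/S}$ has dimension at least $d+1$. Let $\Sigma \subseteq \mbP^N_S$ be the set of points over which the fibre of $W$ has dimension at least $d-1$. It is closed, since $W$ is proper over $\mbP^N_S$. Conditions (1) and (2) hold for $y_{\lambda}$ whenever $\lambda \notin \Sigma$.

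We claim that $\dim \Sigma_s \leq N - r$. Since $d - 1 \geq 1$ and $\dim Z_s \leq d-2$, each closed point $\lambda \in \Sigma_s$ is of one of the following two types.
\begin{itemize}
\item The section $y_{\lambda}$ vanishes on a $(d-1)$-dimensional component of $\Sing X_s$. Such a component has infinitely many closed points outside $Z$. By \eqref{eq:jets}, these $\lambda$ lie in finitely many linear subspaces of codimension at least $r$.
\item The section $y_{\lambda}$ vanishes to order at least two at infinitely many smooth points of $X_s \setminus Z$. By \eqref{eq:jets}, the tuples $(\lambda, z_1, \ldots, z_r)$ with $r$ distinct such points form a set of dimension at most $rd + N - r(d+1) = N - r$.
\end{itemize}
This proves the claim. By the dimension inequality,
\[
\dim \Sigma \leq \dim S + N - r = N - 1.
\]

Fix an ample line bundle on the scheme $\mbP^N_S$. By prime avoidance, we can successively choose zero loci $H_1, \ldots, H_N$ of sections of its positive powers so that $H_j$ contains no irreducible component of $\Sigma \cap H_1 \cap \cdots \cap H_{j-1}$. Then $H_1 \cap \cdots \cap H_N$ is disjoint from $\Sigma$. On the other hand, $N$ hypersurfaces in an $N$-dimensional projective space always meet, so this intersection contains a closed point of the generic fibre of $\mbP^N_S \to S$. The closure $S_1$ of this point is an alteration of $S$ which is disjoint from $\Sigma$. We take $y$ to be the restriction of the universal section to $X \times_S S_1$.
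\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:absolute}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After blowing up $S \setminus U$, we may assume that it is the support of an effective Cartier divisor $E$. Whenever we alter the base, we pull back everything constructed so far, including $U$ and $E$, and keep the notation. Let $d$ be the dimension of the generic fibre.

Call a projective $X$-scheme a \emph{reduced model} if it is flat over $S$ with geometrically reduced fibres, and its morphism to $X$ is an isomorphism over $U$. This notion is stable under alterations of $S$. By Theorem \ref{thm:rft} and Remark \ref{rem:rft}, a reduced model $X_0$ exists after an alteration. Reduced local rings of dimension at most one are Cohen--Macaulay, so we are done if $d \leq 1$. From now on $d \geq 2$.

\medskip
\textbf{The construction.} Suppose that we have a reduced model $X_i$, and let $Z_i \subseteq X_i$ be the locus where its fibres are not Cohen--Macaulay. This locus lies over $E$. It meets each fibre in dimension at most $d-2$, since the fibres are reduced.

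Let $\mcJ_i$ be the ideal given by Lemma \ref{lem:uniform}. Note that the property stated in that lemma is inherited by the extension of $\mcJ_i$ under any alteration of $S$. For $m \gg 0$, the canonical section of $\mcO_S(mE)$ pulls back to a section $x_i$ of $\mcJ_i \cdot \mcO_{X_i}(mE)$. After an alteration, Lemma \ref{lem:bertini} applied to $\mcJ_i$ provides a section $y_i$.

The morphism $B(x_i,y_i) \to X_i$ is an isomorphism over $U$. By Theorem \ref{thm:rft} and Remark \ref{rem:rft}, after one more alteration we get a reduced model $X_{i+1}$ together with a finite morphism
\[
X_{i+1} \to B(x_i,y_i)
\]
which is an isomorphism over $U$. We perform this step for $i = 0, \ldots, d-2$ and set $X' = X_{d-1}$.

\medskip
\textbf{The fibres of $X'$ are Cohen--Macaulay.} Over $U$ this holds by assumption, so let $s \in S \setminus U$. As $S$ is Noetherian and integral, there exist a discrete valuation ring $R$ and a morphism $\Spec R \to S$ sending the generic point to the generic point and the closed point to $s$. Set $V_i = (X_i)_R$. This scheme is flat over $R$, its generic fibre is integral and normal, and its special fibre is reduced. Hence $V_i$ is a normal $R$-variety of dimension $d+1$.

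The pullbacks of $x_i$ and $y_i$ to $V_i$ satisfy the assumptions of Proposition \ref{prop:step}. Indeed, $x_i$ becomes a non-zero element of the maximal ideal of $R$, so the common zero locus $\Gamma$ is the zero set of $y_i$ in the special fibre. By Lemma \ref{lem:bertini}, it has pure codimension two in $V_i$. By the same lemma, at the generic points of $\Gamma$ the scheme $V_i$ is smooth over $R$, and $y_i$ restricts to a uniformiser on the special fibre. This gives assumptions (1) and (2), while (3) holds by the choice of $\mcJ_i$.

The morphism $V_{i+1} \to B(x_i,y_i)_R$ is finite, and it is an isomorphism on generic fibres. Proposition \ref{prop:step} shows that $\lev V_{i+1} \geq \lev V_i + 1$. Since $\lev V_0 \geq 0$, we get
\[
\lev V_{d-1} \geq d - 1 = \dim V_{d-1} - 2.
\]
By Lemma \ref{lem:level}(6), the scheme $V_{d-1}$ is Cohen--Macaulay, and hence so is its special fibre. The latter is obtained from $X'_s$ by a field extension, so $X'_s$ is Cohen--Macaulay.
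\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:absolute}]
Let $k$ be the ground field and let $n = \dim X$. Let $X_0$ be the normalised blow-up of $X \setminus U$, so that $X_0 \setminus U$ is the support of an effective Cartier divisor. If $n \leq 2$, then $X_0$ is Cohen--Macaulay, so assume $n \geq 3$.

Suppose that we have a projective birational morphism $X_i \to X_0$, an isomorphism over $U$, with $X_i$ normal. Let $E$ be the pullback of the above divisor. The non-Cohen--Macaulay locus $Z \subseteq X_i$ lies in $E$ and has codimension at least three. Let $\mcJ$ be given by Lemma \ref{lem:uniform} with $S = \Spec k$, and let $x$ be the canonical section of $\mcO_{X_i}(mE)$, where $m$ is so large that $\mcO_{X_i}(-mE) \subseteq \mcJ$.

For a sufficiently ample $L$, the sections of $\mcJ \cdot L$ define an immersion of $X_i \setminus Z$ into a projective space. Let $y$ be a general such section. It vanishes on no component of $E$, and on no $(n-2)$-dimensional component of $\Sing X_i$ or of $\Sing E_{\mathrm{red}}$. Thus the common zero locus of $x$ and $y$ has pure codimension two, and its generic points lie outside $Z$ and in the smooth loci of $X_i$ and $E_{\mathrm{red}}$. By Bertini's theorem, $y$ restricts to a uniformiser on $E_{\mathrm{red}}$ at these points.

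Proposition \ref{prop:step} therefore applies with $R = k$. The normalisation $X_{i+1}$ of $B(x,y)$ is isomorphic to $X_i$ over $U$ and satisfies $\lev X_{i+1} \geq \lev X_i + 1$. By Lemma \ref{lem:level}(6), we can take $X' = X_{n-2}$.
\end{proof}

\section{Applications}

We now deduce the corollaries stated in the introduction. We freely use the limit and constructibility results of \cite[\S\S 8, 9, 11, 12]{EGA}.

\begin{proof}[Proof of Corollary \ref{cor:birational}]
Apply Theorem \ref{thm:absolute} to the geometric generic fibre. The resulting modification is defined over a finite extension of the function field of $S$. Replace $S$ by its normalisation in this extension, and $X$ by the closure of the modification in a projective space over the base change of $X$. The geometric generic fibre is now integral, normal, and Cohen--Macaulay, so the assumptions of Theorem \ref{thm:main} hold over a dense open subset of $S$.

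Let $X' \to S'$ be the family provided by that theorem. Its properties persist under further alterations, so we can take $S'$ to be regular by \cite[Theorem 4.1]{dJ96}. For $S''$ as in the statement, $X' \times_{S'} S''$ is flat over a regular scheme with Cohen--Macaulay fibres, and hence it is Cohen--Macaulay. A point of codimension one either lies in the generic fibre, which is normal, or is a generic point of a fibre, where the morphism is smooth. Normality follows from Serre's criterion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bounded}]
Let $H$ be the Hilbert scheme of subschemes of $\mbP^M_{\mbZ}$ with Hilbert polynomial $h$, and let $H^{\circ} \subseteq H$ be the open subset parametrising the smooth and geometrically connected ones. Let $S_1, \ldots, S_l$ be the irreducible components of $H_{\mathrm{red}}$ which meet $H^{\circ}$. Apply Theorem \ref{thm:main} to the universal family over each $S_j$, with $U = S_j \cap H^{\circ}$, and let $Y \to T$ be the disjoint union of the resulting families.

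A variety $X$ as in the statement defines a $K$-point of some $S_j \cap H^{\circ}$. This point lifts to $T$ because $K$ is algebraically closed, and the fibre of $Y$ over the lift is $X$ by Theorem \ref{thm:main}(1). The lift extends to $\Spec R$ since $T$ is proper over $\mbZ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:valuation}]
Let $K$ be the fraction field of $R$. The scheme $X$ descends to a projective scheme over a finitely generated subring $A \subseteq R$. The geometric generic fibre over $A$ is integral, normal, and Cohen--Macaulay, so Theorem \ref{thm:main} applies with $S = \Spec A$ and some dense open subset $U$. Let $S' \to S$ be the resulting alteration. The dominant morphism $\Spec K \to S$ lifts to $S'$, and the lift extends to an $S$-morphism $\Spec R \to S'$ by properness. The pullback of the family along this morphism is the required model.
\end{proof}

\end{document}
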